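\documentclass[letterpaper]{article}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A nonlocal minimal surface without tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The extension problem for the fractional Laplacian gives a monotonicity formula for the fractional perimeter, which forces the blowups of minimizers to be cones. We prove that this fails for other integro-differential operators, even with positive, even, homogeneous and real analytic kernels. For every small order we construct such a kernel in $\R^3$, and a minimizer with an isolated singularity at which no blowup is a cone. Consequently there is no monotonicity formula that detects cones for general nonlocal perimeters in any dimension $n\ge3$. The dimension is optimal.
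\end{abstract}

\section{Introduction}

Take a set $E\subset\R^n$ that minimizes the fractional perimeter of order $s\in(0,1)$, and let $U$ be the Caffarelli--Silvestre extension \cite{CS} of $\chi_E-\chi_{E^c}$. Caffarelli, Roquejoffre and Savin \cite{CRS} showed that
\begin{equation}\label{eq:mono}
\Theta(E,R)=R^{s-n}\int_{B_R^+}y^{1-s}|\nabla U|^2\dd x\dd y
\end{equation}
is nondecreasing in $R$, and is constant only when $E$ is a cone. Every blowup of $E$ is therefore a cone. The study of singularities starts from this fact.

The last section of \cite{CS} proposes to treat other operators in the same way. The closest relatives of the fractional Laplacian are those with kernels
\begin{equation}\label{eq:kernel}
K(h)=\frac{a(h/|h|)}{|h|^{n+s}},\qquad a \text{ smooth, positive and even}.
\end{equation}
They are uniformly elliptic, translation invariant and homogeneous. The associated perimeter (see \cite{L}, \cite{CSV}) is
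\[
P_K(E,\Omega)=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E),\qquad L(A,B)=\int_A\int_BK(x-y)\dd y\dd x .
\]
We call $E$ a \emph{strict minimizer} if $P_K(E,\Omega)<P_K(E',\Omega)$ whenever $\Omega$ is bounded and open and $E\triangle E'\subset\Omega$ has positive measure. In the plane, Cinti, Serra and Valdinoci \cite{CSV} proved without any monotonicity formula that nontrivial entire minimizers are half planes, extending \cite{SV}. In higher dimensions one would like a substitute for \eqref{eq:mono}, or at least for its conclusion.

We will show that there is neither. For every small $s$ we find a real analytic kernel \eqref{eq:kernel} in $\R^3$ and a nonconstant periodic function $\varphi$ such that
\begin{equation}\label{eq:E}
E_\varphi=\{0<x_3<f(|x'|)\}\cup\{x_3<-f(|x'|)\},\qquad f(r)=r\big(1+\varphi(\log r)\big),
\end{equation}
is a strict minimizer (Theorem \ref{thm:main}). The aperture of this set oscillates forever as we approach the origin, and none of its blowups is a cone.

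The example lives in a dimension where the neighboring theories have no singularities at all. For constant $a$, Thompson \cite{T} has proved that stable cones in $\R^3$ with smooth link are flat for every $s$. Singular minimizing cones have been found in $\R^7$ for small $s$ by Palatucci \cite{P}, and in $\R^8$ for all $s$ by del Pino and Wei \cite{PW}. Minimizers of smooth, uniformly elliptic \emph{local} surface energies are smooth in $\R^3$ \cite{ASS}, and singular cones first appear in $\R^4$ \cite{M}.

The construction has two steps. First we design a kernel for which the cone $E_0$, given by $\varphi=0$, has a calibration with room to spare. The kernel is concentrated near the directions of the lines contained in $\partial E_0$. As in \cite{DPW} and \cite{P} we compute at $s=0$, and as in \cite{M} and \cite{MY} we fit the energy to the surface. Then we modify the kernel on a very thin set of directions. The calibration does not notice this. But lines in those directions meet the cone again very far away, so the equation for the aperture acquires a delay in the variable $\log r$. The delay produces a Hopf bifurcation.

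We write $x=(x',x_3)$ and $r=|x'|$. For a variable of integration $y'\in\R^2$ we always set
\[
\rho=|y'|,\qquad T=\rho-1,\qquad d=|y'-x'| .
\]
Brackets $\langle\cdot\rangle$ denote the average over an angle $\vartheta$ or over a unit vector $\omega\in\R^2$.

\section{Properties of the curvature}

\subsection{Calibrations}
Let $u_A=\chi_A-\chi_{A^c}$. If $A$ has interior and exterior tangent balls of radius $R$ at $x$, the integral
\begin{equation}\label{eq:S}
S[A](x)=\frac1{8\pi}\int\big(u_A(x+h)+u_A(x-h)\big)K(h)\dd h
\end{equation}
converges, and the integral of the absolute value is at most $CR^{-s}$. It is a negative multiple of the nonlocal mean curvature. The next lemma is a one sided version, in the manner of \cite{DP}, of the calibrations of Cabr\'e \cite{C} and Pagliari \cite{Pa}.

\begin{lemma}\label{lem:cal}
Let $0<s<1$ and let $E\subset\R^n$ have locally finite perimeter. Assume that a linear reflection preserving $K$ maps $E$ onto $E^c$, up to a null set. Suppose we have sets $E_x\subset E$, depending measurably on $x\in E$, such that:
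\begin{enumerate}
\item[i.] For almost every $(x,y)\in E\times E$, exactly one of $y\in E_x$ and $x\in E_y$ holds.
\item[ii.] $E_x$ has interior and exterior tangent balls of radius $R(x)$ at $x$, and $R^{-s}$ is integrable on bounded subsets of $E$.
\item[iii.] $S[E_x](x)>0$ for every $x\in E$.
\end{enumerate}
Then $E$ is a strict minimizer.
\end{lemma}

\begin{proof}
Let $A\subset E$ be bounded. Integrate $u_{E_x}(y)K(x-y)$ over $x\in A$ and $|y-x|>\eps$. The part $y\in A$ cancels by (i), and $u_{E_x}=-1$ on $E^c$. Letting $\eps\to0$ with the help of (ii), we get
\[
L(A,E\setminus A)-L(A,E^c)\ge4\pi\int_AS[E_x](x)\dd x ,
\]
which is positive unless $|A|=0$. By reflection the same holds for $E^c$. For a competitor $E'$, put $A=E\setminus E'$ and $B=E'\setminus E$. Then $P_K(E',\Omega)-P_K(E,\Omega)$ equals
\[
\big[L(A,E\setminus A)-L(A,E^c)\big]+\big[L(B,E^c\setminus B)-L(B,E)\big]+2L(A,B)>0 .\qedhere
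\]
\end{proof}

\subsection{Two formulas}
From now on $n=3$, and $a$ is an even function of $h_3/|h|\in[-1,1]$. Equivalently,
\[
K(h)=\frac{k(h_3/|h'|)}{|h'|^{3+s}},\qquad k(m)=\frac{a(m/\sqrt{1+m^2})}{(1+m^2)^{(3+s)/2}} .
\]
We specify a kernel by either $a$ or $k$, and we set $G(m)=\int_0^mk$. Until the end of section \ref{sec:zero} we only ask that $a$ be bounded and nonnegative, and we let $0\le s\le1/4$. We will see below that \eqref{eq:S} converges for our sets also when $s=0$.

If $A=\{y_3<f_1(y')\}\cup\{f_2(y')<y_3<f_3(y')\}$ with $f_1\le f_2\le f_3$, integration in $h_3$ gives
\begin{equation}\label{eq:graphs}
S[A](x)=\frac1{2\pi}\,\mathrm{PV}\!\int_{\R^2}\frac{G(m_1)-G(m_2)+G(m_3)}{d^{2+s}}\dd y',\qquad m_i=\frac{f_i(y')-x_3}{d}.
\end{equation}
For $s=0$ we can also integrate along the lines of direction $e=(\omega,m)$:
\begin{equation}\label{eq:lines}
S[A](x)=\int_0^\infty k(m)\langle J\rangle\dd m,\qquad J=\int_0^\infty\frac{u_A(x+te)+u_A(x-te)}2\,\frac{\dd t}t .
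\end{equation}
The averages will be computed with the classical formula
\begin{equation}\label{eq:log}
\big\langle\log|p+q\cos\vartheta|\big\rangle=\begin{cases}\log(|q|/2)&\text{if }|p|\le|q|,\\[2pt] \log\big((|p|+\sqrt{p^2-q^2})/2\big)&\text{if }|p|\ge|q|.\end{cases}
\end{equation}
In both cases the value is at least $\log(\max(|p|,|q|)/2)$.

\subsection{The cone and its leaves}
The cone $E_0$ has the two components $W=\{0<x_3<r\}$ and $D=\{x_3<-r\}$. Both $x\mapsto-x$ and $x_3\mapsto-x_3$ exchange it with its complement.

We define a function $\Psi>0$ on $E_0$, homogeneous of degree $3/2$. Fix a smooth concave function $\beta$ on $[0,1]$ with $\beta(\tau)=\tau$ for $\tau\le1/3$ and $\beta(\tau)=1-\tau$ for $\tau\ge2/3$. Fix also a smooth, radial, convex function $F$ on $\R^2$ with
\[
F=F(0)+e^{-1/r}\ \text{ near }0,\qquad F=r+r^{-1/2}\ \text{ for }r\ge2 .
\]
Then $0<F'<1$ and $F-rF'>0$ for $r>0$, so the dilates of the graph of $-F$ foliate $D$. Set
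\[
\Psi=r^{3/2}\beta(x_3/r)\ \text{ in }W,\qquad \Psi=t^{3/2}\ \text{ on }\{x_3=-tF(x'/t)\}\subset D .
\]
By concavity of $\beta$,
\begin{equation}\label{eq:Psi}
\partial_r\Psi>0\quad\text{and}\quad\Psi\ge c\,r^{1/2}\min(x_3,r-x_3)\quad\text{in }W .
\end{equation}
To compare points in different components we use a second function, $\psi=\min(2x_3,r-x_3)$ in $W$ and $\psi=|x_3|-r$ in $D$. For $x\in E_0$ let
\[
\begin{split}
E_x={}&\{y\text{ in the component of }x:\ \Psi(y)>\Psi(x)\}\\
&\cup\{y\text{ in the other component}:\ \psi(y)>\psi(x)\},
\end{split}
\]
and abbreviate $S(x)=S[E_x](x)$. This function is axially symmetric and homogeneous of degree $-s$.

Away from the origin, $\Psi$ is smooth up to $\partial E_0$ and has no critical points. So (i) and (ii) of Lemma \ref{lem:cal} hold, with $R(x)=c|x|$. Moreover $E_0\setminus E_x$ lies within distance $C|x|$ of $\partial E_0$, and $u_{E_0}$ is odd. For $|x|=1$, the integrand in \eqref{eq:S} is therefore supported on a fraction at most $C\min(t,1/t)$ of the sphere $|h|=t$. It follows that $S(x)$ is defined for $s=0$. It also follows that $S$ is jointly continuous in $x\in E_0$, in $s\in[0,1/4]$, and in $a$ with respect to bounded convergence almost everywhere.

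The same applies to the number
\[
\Lambda=\Lambda(a,s)=S[E_0](x',-1),\qquad|x'|=1 .
\]
By symmetry, $S[E_0]$ equals $-\Lambda$ at $(x',1)$ and $0$ at $(x',0)$. So $E_0$ is stationary exactly when $\Lambda=0$.

For $0<m<1$, the line through $(x',-1)$ with direction $(\omega,m)$ crosses the plane at $t_1=1/m$, and the lower cone again at $t_2=-2(m+x'\cdot\omega)/(1-m^2)$. In every position of these points we have $J=\log(|t_2|/t_1)$. By \eqref{eq:log}, if $k$ is supported in $[-1,1]$,
\begin{equation}\label{eq:Lambda}
\Lambda(a,0)=\int_0^1k(m)\log\frac m{1-m^2}\dd m .
\end{equation}

\subsection{Points near the boundary}\label{sec:near}
Let $|x'|=1$, and let $x\in E_0$ be at a small vertical distance $\delta$ from the plane (P), the upper cone (U) or the lower cone (L). For $\rho\ge C\delta^{2/3}$, the set $E_x$ is bounded by the following graphs.
\[
\begin{array}{c|c|ccc}
 &x_3&f_1&f_2&f_3\\ \hline
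\text{(P)}&\delta&-\rho-2\delta&\delta\rho^{-1/2}&\rho-\delta\rho^{-1/2}\\
\text{(U)}&1-\delta&-\rho-\delta&\del\rho^{-1/2}&\rho-\delta\rho^{-1/2}\\
\text{(L)}&-1-\delta&-\rho-\delta\rho^{-1/2}&\delta/2&\rho-\delta
\end{array}
\]
Let $S^\flat(\delta)$ be the right hand side of \eqref{eq:graphs} with these expressions used for all $\rho>0$. Then $S^\flat(0)$ is $0$, $-\Lambda$ or $\Lambda$ respectively, and
\begin{equation}\label{eq:flat}
|S(x)-S^\flat(\delta)|\le C\|G\|_\infty\,\delta^{4/3}.
\end{equation}

In each case one graph passes through $x$. We call its term in \eqref{eq:graphs} the \emph{singular term}, and the other two the \emph{regular terms}. The inversion $y'\mapsto y'/\rho^2$ takes $d$ to $d/\rho$, and multiplies the measure $d^{-2-s}\dd y'$ by $\rho^{s-2}$. The principal value can be computed by removing the invariant sets $\{d^2<\eps^2\rho\}$. Folding $\{\rho<1\}$ onto $\{\rho>1\}$, we find that the singular term contributes to $S^\flat(\delta)-S^\flat(0)$ the amount
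\begin{equation}\label{eq:I}
I=\frac1{2\pi}\int_{\rho>1}\frac{g(\nu)-\rho^{s-2}g(\rho^{3/2}\nu)}{d^{2+s}}\dd y',\qquad\nu=\delta(1-\rho^{-1/2}).
\end{equation}
Here $g(\nu)$ is the nonnegative increasing function given in cases (P), (U), (L) by
\[
G\Big(\frac\nu d\Big),\qquad G\Big(\frac{T+\nu}d\Big)-G\Big(\frac Td\Big),\qquad G\Big(\frac Td\Big)-G\Big(\frac{T-\nu}d\Big).
\]

\begin{lemma}\label{lem:cont}
In each case $|S(x)-S^\flat(0)|\le C\|a\|_\infty\delta$. Suppose moreover that $k$ is continuous outside a finite set $Z$ with $0\notin Z$. Let $s_j\to s$ and $\delta_j\to0$, and let $a_j$ be uniformly bounded with $k_j\to k$ locally uniformly outside $Z$. Then $(S_j^\flat(\delta_j)-S_j^\flat(0))/\delta_j$ converges to the derivative $(S^\flat)'(0)$.
\end{lemma}

\begin{proof}
The function $g$ is Lipschitz with constant $\|k\|_\infty/d$. So the integrand in \eqref{eq:I} is bounded by $C\|a\|_\infty\,\delta\min(1,T^2)\,d^{-3-s}$.

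In the regular terms, $m_i$ changes by at most $C\delta(1+\rho^{-1/2})/d$. For small $d$ we have $|m_i|\ge c/d$, where $k\le C\|a\|_\infty d^3$. The change of these integrands is thus bounded by
\[
C\|a\|_\infty\,\delta\,(1+\rho^{-1/2})\min(1,d^3)\,d^{-3-s}.
\]
Both bounds are integrable, uniformly in $s$. At $\delta=0$ the slopes $m_i$ avoid $Z$ for almost every $y'$. The lemma follows from dominated convergence and \eqref{eq:flat}.
\end{proof}

\section{A kernel of order zero}\label{sec:zero}
In this section $s=0$, except in the final corollary. For small $w$ and $v$, consider the two kernels
\[
k_1=\frac1w\chi_{\{1-w<|m|<1\}},\qquad k_0=\frac1v\chi_{\{|m|<v\}} .
\]
They charge the directions close to the cones and to the plane. We attach the subscripts $1$ and $0$ to the corresponding $G$, $S$, $I$ and $\Lambda$. Put
\[
\ell_1=\int_0^1k_1\log\frac1{1-m}\dd m=1+\log\frac1w,\qquad\ell_0=\int_0^1k_0\log\frac1m\dd m=1+\log\frac1v .
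\]
By \eqref{eq:Lambda},
\begin{equation}\label{eq:Ls}
\Lambda_1=\ell_1-\log2+o(1),\qquad\Lambda_0=-\ell_0+o(1).
\end{equation}
Unless indicated, constants do not depend on $w$ or $v$.

\begin{lemma}\label{lem:cones}
There is $\delta_1>0$ such that, in cases \textup{(U)} and \textup{(L)}, for $\delta\le\delta_1$ and all small $w$ and $v$,
\[
S_1(x)-S_1^\flat(0)\ge2\delta,\qquad S_0(x)-S_0^\flat(0)\ge-C\delta .
\]
\end{lemma}

\begin{proof}
\emph{The regular terms.} The term of the opposite cone does not depend on $\delta$. For the plane we use the following identity, valid for both kernels:
\[
\int_0^\infty\big(G(p/d)-G(1/d)\big)\frac{\dd d}d=\log p .
\]
In case (L) it shows that the plane contributes $-\log(1+3\delta/2)$. In case (U) the plane gives the term $G((1-\eta)/d)$, with $\eta=\delta(1+\rho^{-1/2})$. The set $\{\eta>1/2\}$ has area $O(\delta^4)$. On the ray from $x'$ that makes an angle $\vartheta$ with $x'$ we have $\rho\ge|\sin\vartheta|$. So on the rest of that ray $\eta\le\min(1/2,\delta+\delta|\sin\vartheta|^{-1/2})$. Applying the identity on each ray, we see that the contribution is at least $-C\delta$.

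\emph{The singular term for $k_0$.} For $\rho\le(2\delta)^{-2}$ we have $\rho^{3/2}\nu\le T/2$. Since $mk_0(m)\le1$, the function $g$ is Lipschitz on $[0,T/2]$ with constant $2/T$. The numerator in \eqref{eq:I} is then bounded by $C\delta\min(T,1/T)$. For larger $\rho$ the negative term contributes $O(\delta^4)$. Hence $I_0\ge-C\delta$.

\emph{The singular term for $k_1$.} We claim that
\begin{equation}\label{eq:gain}
I_1\ge\frac1{2\pi}\int_{\rho>1}(1-\rho^{-1/2})\frac{g(\nu)}{d^2}\dd y'-C\delta .
\end{equation}
In case (L), $g$ is concave on $[0,T]$, because $G_1$ is convex on $[0,1]$ and $T\le d$. So $g(\rho^{3/2}\nu)\le\rho^{3/2}g(\nu)$ for $\rho\le(2\delta)^{-2}$, and the claim follows.

In case (U) concavity holds only after averaging on circles. Fix $\rho$, write $d^2=1+\rho^2-2\rho\cos\vartheta$, and let $N(\tau)=\langle G_1(\tau/d)\,d^{-2}\rangle$. Changing variables from $\vartheta$ to $m=\tau/d$, we obtain for $\rho-1\le\tau\le(1-w)\rho$
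\[
N'(\tau)=\frac2{\pi\tau}\int_0^1\frac{k_1(m)\dd m}{\sqrt{\big(\tau^2/m^2-(\rho-1)^2\big)\big((\rho+1)^2-\tau^2/m^2\big)}} .
\]
The product under the root increases with $\tau$ as long as $\tau^2/m^2\le\rho^2+1$. So $N$ is concave on this interval. The interval contains $[T,T+\rho^{3/2}\nu]$ if $\rho\le1/(2w)$ and $\rho\le(2\delta)^{-2/3}$, and for these $\rho$ we argue as before.

For the remaining $\rho$ we estimate the negative term of \eqref{eq:I} directly. On $\{\rho>(2\delta)^{-2/3}\}$ we use $g\le1$ and lose $C\delta^{4/3}$. On $\{\rho>1/(2w)\}$ we use $g(\rho^{3/2}\nu)\le\rho^{3/2}\delta/(wd)$ and lose $C\delta\sqrt w$. This proves \eqref{eq:gain}.

Now let $w,\delta\le\delta_1$, and keep in \eqref{eq:gain} only the region
\[
\frac{4\delta_1}w<\rho<\frac{8\delta_1}w,\qquad\frac w3<1-\frac Td<\frac{2w}3 .
\]
There $\nu/d\le w/3$, so $g(\nu)=\nu/(wd)\ge c\delta/\delta_1$. Since $d^2=T^2+4\rho\sin^2(\vartheta/2)$, for each $\rho$ the admissible angles have measure at least $c\sqrt{w\rho}\ge c\sqrt{\delta_1}$. Altogether
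\[
S_1(x)-S_1^\flat(0)\ge(c\,\delta_1^{-1/2}-C)\,\delta ,
\]
with absolute constants. It only remains to fix $\delta_1$ small.
\end{proof}

\begin{lemma}\label{lem:plane}
In case \textup{(P)}, $S_0(x)\ge c\log(1+\delta/v)-C\delta$.
\end{lemma}

\begin{proof}
Here $g$ is concave on $[0,\infty)$. As in \eqref{eq:gain},
\[
I_0\ge c\int_2^\infty\min\Big(1,\frac\delta{v\rho}\Big)\frac{\dd\rho}\rho\ge c\log(1+\delta/v).
\]
The sum $G_0(m_1)+G_0(m_3)$ vanishes for $\rho\ge1/2$. For $C\delta^{2/3}<\rho<1/2$ it is at least $-\log(|m_1|/m_3)\ge-C\delta\rho^{-3/2}$, again because $mk_0\le1$. Smaller values of $\rho$ contribute $O(\delta^{4/3})$.
\end{proof}

\begin{lemma}\label{lem:W}
Let $x\in W$ with $r=1$ and $x_3\le1-\delta_1$. If $w$ is small, then $S_1(x)\ge1-\Lambda_1$. If in addition $x_3\ge\delta_0>0$ and $v$ is small, then $S_0(x)\ge\ell_0-C(\delta_0)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:lines}. Let $\mathbf n$ be the unit normal to $\partial E_x$ at $x$. The integrand of $J$ vanishes for $t<c|\mathbf n\cdot e|$. So the range $t<t_0$ contributes at least $\log|\mathbf n\cdot e|-C(t_0)$. By \eqref{eq:log}, the average of $\log|\mathbf n\cdot e|$ is bounded below when $m\ge1/2$. It is also bounded below for all $m$ when $x_3\ge\delta_0$, since $\mathbf n$ is then uniformly non vertical by \eqref{eq:Psi}.

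Let $1-w<m<1$. The point $y=x+te$ satisfies $y_3\ge t/2$ and
\[
|y'|-y_3\ge x'\cdot\omega-1+\delta_1+(1-m)t .
\]
By \eqref{eq:Psi}, $y\in E_x$ whenever the right hand side is at least $\delta_1/2$ and $t\ge t_0(\delta_1)$. The integrand of $J$ is then nonnegative. For every $\omega$ this happens once $t\ge t_0+2/(1-m)$. For the fraction $p=p(\delta_1)>0$ of directions with $x'\cdot\omega\ge1-\delta_1/2$, it happens for all $t\ge t_0$. Thus $S_1(x)\ge-(1-p)\ell_1-C(\delta_1)$, and the first statement follows from \eqref{eq:Ls}.

Let $0<m<v$ and $x_3\ge\delta_0$. Then $x+te\in E_x$ for all $t\ge t_0(\delta_0)$, and also $x-te\in E_x$ for $t_0\le t\le\delta_0/(2m)$. This gives the second statement.
\end{proof}

\begin{lemma}\label{lem:D}
Let $x\in D$ with $x_3=-1$ and $r\le1/(1+\delta_1)$. There is $c_1=c_1(\delta_1)>0$ such that $S_1(x)\ge\Lambda_1+c_1$ for small $w$. For every $\gamma\in(0,1)$ and small $v$, we have $S_0(x)\ge-(1+\gamma)\ell_0-C(\gamma)$.
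\end{lemma}

\begin{proof}
The leaf through $x$ is the graph of $-F_x$, where $F_x$ is a dilate of $F$ by a factor in a compact subset of $(0,\infty)$. We have $F_x(x')=1$ and $|\nabla F_x(x')|\le1-c$. Put $\psi=\psi(x)=1-r$.

For $0<m<1$, the point $y=x+te$ satisfies $|y'|-y_3>\psi$ for all $t>0$. So it belongs to $E_x\cap W$ exactly when $t>t_1=(1+\psi/2)/m$.

Let $1-w<m<1$. By convexity the upward ray does not meet $E_x\cap D$. The downward ray lies in $E_x$ exactly for $t<t_2$, where $t_2$ is the positive root of
\[
H(t):=F_x(x'-t\omega)-1-t=-(1-m)t .
\]
The function $H$ is convex and decreasing, with $H(0)=0$, $H'(0)\le-c$ and $H(\infty)=-1-x'\cdot\omega$. Hence $t_2\to\infty$ and $(1-m)t_2\to1+x'\cdot\omega$ uniformly as $w\to0$. Since $J=\log(t_2/t_1)$, formulas \eqref{eq:log} and \eqref{eq:Ls} give
\[
S_1(x)-\Lambda_1\longrightarrow\log\frac{1+\sqrt{1-r^2}}{1+\psi/2}\ge\log\frac{1+\psi}{1+\psi/2}
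\]
uniformly in $x$. This proves the first statement.

Now let $0<m<v$. The difficulty is the top of the leaf, where the tangent plane is horizontal. This is why $F$ was made flat at the origin. Put $q=|\nabla F_x(x')|$. On bounded sets, $|D^jF|\le C(j,\gamma)|\nabla F|^{1-\gamma}$ for all $j\ge2$. Let $M$ be the supremum of $|D^2F_x|$ on the disc of radius $v^\gamma$ about $x'$. Taylor's formula of order larger than $1/\gamma$ gives
\[
v^\gamma M\le C(\gamma)(v^\gamma q^{1-\gamma}+v)\le C(\gamma)(q+v).
\]
Therefore the integrand of $J$ vanishes for
\[
t<c(\gamma)\,v^\gamma\,\frac{|m+\nabla F_x(x')\cdot\omega|}{q+v},
\]
and it is nonnegative for $t>2/m$. By \eqref{eq:log},
\[
\langle J\rangle\ge-\log\frac1m-\gamma\log\frac1v-\log\frac{q+v}{\max(m,q)}-C(\gamma).
\]
The last logarithm is at most $\log(1+v/m)$, whose integral against $k_0$ is bounded.
\end{proof}

\begin{prop}\label{prop:zero}
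Let $k_*=k_1+\lambda k_0$ with $\lambda=-\Lambda_1/\Lambda_0$, so that $\Lambda=0$. For suitable $w$ and $v$, this kernel satisfies $S(x)\ge c\dist(x,\partial E_0)/|x|$ in $E_0$.
\end{prop}

\begin{proof}
Fix $\delta_1$ as in Lemma \ref{lem:cones}. Then fix $w$ so small that the lemmas above apply and $\Lambda_1\ge1$. As $v\to0$ we have $\lambda\to0$ and $\lambda\ell_0\to\Lambda_1$.

Consider first case (P) with $\delta\le\delta_0$. By Lemmas \ref{lem:cont} and \ref{lem:plane} and the concavity of the logarithm,
\[
S(x)\ge\delta\Big(\frac{c\lambda\log(1+\delta_0/v)}{\delta_0}-C\lambda-C(w)\Big).
\]
The parenthesis tends to $c\Lambda_1/\delta_0-C(w)$ as $v\to0$. We fix $\delta_0$ so that this is at least $2$.

In cases (U) and (L) with $\delta\le\delta_1$, Lemma \ref{lem:cones} gives $S(x)\ge(2-C\lambda)\delta$. In the rest of $W$, Lemma \ref{lem:W} gives $S\ge1-o(1)$ as $v\to0$. In the rest of $D$, Lemma \ref{lem:D} gives $S\ge c_1-\gamma\Lambda_1-o(1)$. We take $\gamma=c_1/(2\Lambda_1)$, and finally $v$ small.
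\end{proof}

Let $a_*$ be the function that corresponds to $k_*$ when $s=0$. It has six jumps.

\begin{cor}\label{cor:open}
There is $\eta>0$ with the following property. Let $\mathcal U$ be the convex set of continuous even functions with $0<a<\sup a_*+5$, and with $|a-a_*|<\eta$ at distance at least $\eta$ from the jumps of $a_*$. If $a\in\mathcal U$, $0\le s\le\eta$ and $\Lambda(a,s)=0$, then
\[
S(x)\ge\eta\,\dist(x,\partial E_0)\,|x|^{-1-s}\quad\text{in }E_0 .
\]
\end{cor}

\begin{proof}
Otherwise there are $a_j$, $s_j$ and unit vectors $x_j$ that violate the statement with $\eta=1/j$. We may assume that $x_j$ converges. If the limit is in $E_0$, the joint continuity of $S$ contradicts Proposition \ref{prop:zero}. If it is on $\partial E_0$, we use that $S_j^\flat(0)=0$. By \eqref{eq:flat} and Lemma \ref{lem:cont}, the kernel $k_*$ then has $(S^\flat)'(0)\le0$ in one of the three cases. This also contradicts Proposition \ref{prop:zero}.
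\end{proof}

\section{Oscillating solutions}

We look for stationary sets of the form \eqref{eq:E}. The reflection $x_3\mapsto-x_3$ exchanges $E_\varphi$ with its complement. So the curvature vanishes on the plane, and it is enough to make it vanish on the upper sheet.

Let $\cS(\varphi,a)(\sigma)$ be $e^{s\sigma}$ times the value of $S[E_\varphi]$ on that sheet at $r=e^\sigma$. We rescale to $|x'|=1$ and fold the singular term as in section \ref{sec:near}. With
\[
\mu(\sigma)=\frac{\rho\,\varphi(\sigma+\log\rho)-\varphi(\sigma)}d,\qquad\tilde\mu(\sigma)=\frac{\rho\,\varphi(\sigma+\log\rho)+\varphi(\sigma)}d,
\]
the result is
\begin{equation}\label{eq:cS}
\begin{split}
2\pi\,\cS(\varphi,a)(\sigma)={}&\int_{\rho>1}\Big[G\Big(\frac Td+\mu(\sigma)\Big)-\rho^{s-2}G\Big(\frac Td+\mu(\sigma-\log\rho)\Big)\Big]\frac{\dd y'}{d^{2+s}}\\
&+\int_{\R^2}\Big[G\Big(\frac{1+\varphi(\sigma)}d\Big)-G\Big(\frac{\rho+1}d+\tilde\mu(\sigma)\Big)\Big]\frac{\dd y'}{d^{2+s}} .
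\end{split}
\end{equation}
In particular $\cS(0,a)=-\Lambda$.

\subsection{The symbol}
The linearization of \eqref{eq:cS} at $\varphi=0$ multiplies $e^{i\xi\sigma}$ by $X(\xi)=X(\xi;a,s)$, where
\begin{equation}\label{eq:X}
\begin{split}
2\pi X(\xi)={}&\int_{\rho>1}(\rho^{1+i\xi}-1)(1-\rho^{s-2-i\xi})\,k\Big(\frac Td\Big)\frac{\dd y'}{d^{3+s}}\\
&+\int_{\R^2}\Big[k\Big(\frac1d\Big)-(\rho^{1+i\xi}+1)\,k\Big(\frac{\rho+1}d\Big)\Big]\frac{\dd y'}{d^{3+s}} .
\end{split}
\end{equation}
For large $\rho$, the sum of the two integrands is $O(\|a\|_{C^1}\rho^{-3})$. If we add them before integrating, $X(\xi)$ is defined also for $s=0$. It is linear in $a$, and continuous in $(a,s)\in C^1\times[0,1/4]$. The same is true of $\Lambda$.

Suppose that $s>0$ and that $a$ is positive and continuous. The second integral in \eqref{eq:X} is bounded in $\xi$. In the first one,
\[
\re\,(\rho^{1+i\xi}-1)(1-\rho^{s-2-i\xi})=T(1-\rho^{s-2})-(\rho+\rho^{s-2})\big(1-\cos(\xi\log\rho)\big),
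\]
and $\langle k(T/d)\,d^{-3-s}\rangle\ge cT^{-2-s}$ for $1<\rho<2$. Consequently
\begin{equation}\label{eq:elliptic}
\re X(\xi)\le C-c|\xi|^{1+s}.
\end{equation}

The next lemma describes the delay. A bump of $k$ at distance $\eps$ from $m=1$ couples the radius $r$ with radii of order $r/\eps$. When $s=0$, its effect on $X$ does not decay as $\eps\to0$.

\begin{lemma}\label{lem:bump}
Given $s\in[0,1/4]$ and $\xi\neq0$, there are $b\in C_c^\infty(1,2)$, with $0\le b\le1$, and a complex number $\kappa\ne0$ such that the kernels $k(m)=b\big((1-|m|)/\eps\big)$ satisfy
\[
X(\xi)=\eps^s\big(\kappa\,\eps^{-i\xi}+o(1)\big),\qquad\Lambda=o(\eps^s)\qquad\text{as }\eps\to0 .
\]
\end{lemma}

\begin{proof}
Since $\rho+1\ge d$, the second integral in \eqref{eq:X} reduces to the term $k(1/d)$, which contributes $O(\eps)$.

In the first integral, $k(T/d)$ vanishes for $\rho>2/\eps$. For each smaller $\rho$, it is supported on a set of angles of measure at most $CT\sqrt{\eps/\rho}$, on which $d$ is comparable to $T$. So the part $\rho<2$ is $O(\sqrt\eps)$. For $\rho>2$ we substitute $\rho=R/\eps$, and note that $(1-T/d)/\eps\to(1-\cos\vartheta)/R$. After averaging in $\vartheta$ and dividing by $\eps^s$, the integrand is dominated by $CR^{-1/2-s}$ on $(0,2)$. Therefore
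\[
\begin{split}
\eps^{-s+i\xi}X(\xi)\longrightarrow\kappa&=\int_0^\infty\Big\langle b\Big(\frac{1-\cos\vartheta}R\Big)\Big\rangle R^{z-1}\dd R\\
&=\frac{2^z\,\Gamma(z+\frac12)}{\sqrt\pi\,\Gamma(z+1)}\int_1^2b(t)\,t^{-z-1}\dd t,\qquad z=-s+i\xi .
\end{split}
\]
This is not zero if $b$ is a narrow bump.

For $s=0$, formula \eqref{eq:Lambda} gives $\Lambda=O(\eps|\log\eps|)$. For $s>0$, use \eqref{eq:cS} with $\varphi=0$. We have $|G|\le\eps$, and the second integrand vanishes for $d<1$. So $\Lambda=O(\eps)$.
\end{proof}

\begin{lemma}\label{lem:root}
For every small $s>0$ there are an even polynomial $a_0\in\mathcal U$ and an integer $N\ge1$ such that
\[
\Lambda=0,\qquad X(N)=0,\qquad X(j)\ne0\ \text{ for all integers }j>N .
\]
Moreover, $a\mapsto(\Lambda,X(N))$ maps the even polynomials onto $\R\times\mathbb C$.
\end{lemma}

\begin{proof}
We first take $s=0$. Multiply the part $k_1$ of $k_*$ by a number slightly larger or slightly smaller than $1$, mollify, and add a tiny positive constant to $a$. This gives smooth functions $a^\pm\in\mathcal U$, below $\sup a_*+1$, with $\pm\Lambda>0$.

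Now apply Lemma \ref{lem:bump} with $\xi=1$. Along a suitable sequence $\eps\to0$, the number $\kappa\eps^{-i}$ has any prescribed argument. By adding to $a^\pm$ many such bumps, we can move $X(1)$ into any open quadrant, while changing $\Lambda$ as little as we like. We take the bumps with disjoint supports, very close to $|m|=1$. They add less than $3$ to $a$, so we stay in $\mathcal U$.

We obtain eight elements of $\mathcal U$ for which $(\Lambda,\re X(1),\im X(1))$ lies in the eight open octants of $\R^3$. By continuity, this remains true if we replace them by even polynomials that are close in $C^1$, and let $s$ be any small positive number. The convex hull of eight such points contains the origin. So some convex combination $a_0\in\mathcal U$ has $\Lambda=0$ and $X(1)=0$. By \eqref{eq:elliptic}, there is a largest integer $N\ge1$ with $X(N)=0$.

Finally, suppose that $\alpha\Lambda+\re(\zeta X(N))$ vanishes on even polynomials, for some $\alpha\in\R$ and $\zeta\in\mathbb C$. By density it vanishes on the bumps of Lemma \ref{lem:bump} with $\xi=N$. This forces $\zeta=0$. Since $\Lambda$ is not identically zero, $\alpha=0$ too.
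\end{proof}

\subsection{Bifurcation}
We follow the method of Crandall and Rabinowitz \cite{CR}, which was used for the nonlocal mean curvature in \cite{CFSW}. Our parameter is the kernel. For functions of period $2\pi/N$, written as $\varphi=\sum_j\varphi_je^{ijN\sigma}$, we use the norms
\[
\|\varphi\|_{\cA}=\sum_je^{|j|}|\varphi_j|,\qquad\|\varphi\|_{\cA'}=\sum_je^{|j|}(1+|j|)^{1+s}|\varphi_j| .
\]
The space $\cA$ is a Banach algebra of analytic functions, and translations act on it isometrically.

\begin{lemma}\label{lem:smooth}
Let $s>0$. There is a ball about the origin in $\cA'$ on which $\varphi\mapsto\cS(\varphi,a)$ is an analytic map into $\cA$, for every even polynomial $a$.
\end{lemma}

\begin{proof}
For real $m$, the function $G$ is holomorphic in the disc of radius $(1+|m|)/2$ about $m$, and $|G'|\le C(1+|m|)^{-3}$ there. So $G(m+\mu)$ is given by a convergent power series for complex valued $\mu\in\cA$ with $\|\mu\|_\cA\le(1+|m|)/4$. For two such functions,
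\begin{equation}\label{eq:lip}
\|G(m+\mu)-G(m+\mu')\|_\cA\le C(1+|m|)^{-3}\|\mu-\mu'\|_\cA .
\end{equation}
Each integrand in \eqref{eq:cS} is thus a holomorphic function of $\varphi$. It suffices to bound the integrals of their norms.

In the second integral, both perturbations have norm at most $m\|\varphi\|_\cA$, where $m$ is the unperturbed slope. So the bracket is bounded in $\cA$. As $d\to0$, each of its two terms is $G(\infty)+O(d^2)$. This is integrable because $s>0$.

In the first integral, $|\rho^{1+i\xi}-1|\le(1+|\xi|)d$ and $|1-\rho^{-i\xi}|\le\min(2,|\xi|d)$. Hence $\|\mu\|_\cA\le C\|\varphi\|_{\cA'}$, and
\[
\begin{split}
\int_{\rho>1}\|\mu-\mu(\cdot-\log\rho)\|_\cA\frac{\dd y'}{d^{2+s}}
&\le C\sum_je^{|j|}(1+|j|)|\varphi_j|\int_0^\infty\frac{\min(1,|j|t)}{t^{1+s}}\dd t\\
&\le C\|\varphi\|_{\cA'} .
\end{split}
\]
We conclude by \eqref{eq:lip} and the bound $1-\rho^{s-2}\le2\min(1,d)$.
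\end{proof}

\begin{prop}\label{prop:hopf}
Let $s$, $a_0$ and $N$ be as in Lemma \ref{lem:root}. For small $\eps\neq0$ there are even polynomials $a_\eps$ of bounded degree and nonconstant real functions $\varphi_\eps\in\cA'$ such that $\cS(\varphi_\eps,a_\eps)=0$. As $\eps\to0$, we have $a_\eps\to a_0$ and $\varphi_\eps\to0$.
\end{prop}

\begin{proof}
Choose a three dimensional space $V$ of even polynomials that $(\Lambda,X(N))$ maps onto $\R\times\mathbb C$. We look for solutions of the form
\[
a=a_0+p,\qquad\varphi=\eps(\cos N\sigma+\theta),
\]
where $p\in V$, and $\theta\in\cA'$ is real and contains only the modes $|j|\ge2$. Let $\overline\cS$ be the mean value of $\cS(\varphi,a)$, and set
\[
\mathcal H(\eps,\theta,p)=\overline\cS+\frac{\cS-\overline\cS}\eps .
\]
The map $\cS$ is linear in $a$, and $\cS(0,a)$ is a constant function. So by Lemma \ref{lem:smooth}, $\mathcal H$ extends smoothly to $\eps=0$, with
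\[
\mathcal H(0,\theta,p)=-\Lambda(p)+\re\big(X(N;p)e^{iN\sigma}\big)+\sum_{|j|\ge2}X(jN;a_0+p)\,\theta_je^{ijN\sigma}.
\]
This vanishes at $(\theta,p)=(0,0)$. There the derivative in $p$ is an isomorphism onto the modes $|j|\le1$. The derivative in $\theta$ is an isomorphism onto the modes $|j|\ge2$ of $\cA$, by \eqref{eq:elliptic} and the choice of $N$. The implicit function theorem gives the solutions.
\end{proof}

\section{Blowups and monotonicity formulas}

A \emph{blowup} of $E$ at the origin is a limit in $L^1_{\mathrm{loc}}$ of dilates $t_jE$, with $t_j\to\infty$.

\begin{thm}\label{thm:main}
There is $s_0>0$ such that the following holds for every $s\in(0,s_0)$. There exist an even polynomial $a$, positive on $[-1,1]$, and a nonconstant, periodic, real analytic function $\varphi>-1$, such that $E_\varphi\subset\R^3$ is a strict minimizer for the kernel
\[
K(h)=a(h_3/|h|)\,|h|^{-3-s}.
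\]
The boundary of $E_\varphi$ is real analytic away from the origin. No blowup of $E_\varphi$ at the origin is a cone.
\end{thm}

\begin{proof}
We take $a=a_\eps$ and $\varphi=\varphi_\eps$ from Proposition \ref{prop:hopf}, with $\eps$ small. The set $E_\varphi$ is invariant under dilation by $e^{2\pi/N}$. So its blowups are exactly its own dilates. None of them is a cone, because $\varphi$ is not constant. We only have to prove minimality.

Fix a smooth function $\zeta$ on the unit sphere that equals $1$ on $\{|x_3|\le2r\}$ and vanishes near the poles. Let
\[
\Phi(x)=\Big(x',\ x_3\big(1+\zeta(x/|x|)\,\varphi(\log r)\big)\Big).
\]
For small $\eps$ this is a diffeomorphism of $\R^3\setminus\{0\}$ that takes $E_0$ to $E_\varphi$. As $\eps\to0$ it tends to the identity in $C^2$, uniformly on dyadic annuli after rescaling. To the point $\Phi(x)$ we assign the set $\Phi(E_x)$. Conditions (i) and (ii) of Lemma \ref{lem:cal} are inherited from $E_0$. We must check that
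\[
S_\eps(x):=S[\Phi(E_x)](\Phi(x))>0\qquad\text{for all }x\in E_0,
\]
where the kernel is $a_\eps$.

Suppose this fails at points $x_\eps$, along a sequence $\eps\to0$. A dilation only translates $\varphi$, so we can assume that $x_\eps\to x\ne0$. If $x\in E_0$, then $S_\eps(x_\eps)$ converges to $S(x)$, computed with $a_0$. This is positive by Corollary \ref{cor:open}, a contradiction.

If $x\in\partial E_0$, we normalize $|x_\eps'|=1$. We are in one of the cases of section \ref{sec:near}, with $\delta\to0$. Define $S^\flat_\eps$ by the same table, with $x_3$ multiplied by $1+\varphi(0)$ and each $f_i$ by $1+\varphi(\log\rho)$. As before, $S_\eps(x_\eps)=S_\eps^\flat(\delta)+O(\delta^{4/3})$. Since $E_\varphi$ is stationary, $S^\flat_\eps(0)=0$. The slopes $m_i$ are affine in $\delta$, and
\[
(S^\flat_\eps)'(\delta)=\frac1{2\pi}\,\mathrm{PV}\!\int_{\R^2}\sum_{i=1}^3(-1)^{i+1}k_\eps(m_i)\,\partial_\delta m_i\,\frac{\dd y'}{d^{2+s}} .
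\]
In the singular term, $m_i$ and $\partial_\delta m_i$ are difference quotients of functions that are bounded in $C^2$ near $x'$. The functions $k_\eps$ are even and uniformly Lipschitz. Pairing $y'$ with $2x'-y'$, we can therefore bound this integrand by $Cd^{-1-s}$ near $x'$. The rest of the integral is dominated in the same way as the regular terms in Lemma \ref{lem:cont}.

So as $\eps,\delta\to0$, the derivative $(S^\flat_\eps)'(\delta)$ converges to $(S^\flat)'(0)$, computed with $a_0$. This number is positive by Corollary \ref{cor:open}. Hence $S_\eps(x_\eps)\ge c\delta$ for small $\eps$, which is again a contradiction. Lemma \ref{lem:cal} now applies.
\end{proof}

\begin{cor}\label{cor:mono}
Let $n\ge3$ and $0<s<s_0$. There is a kernel \eqref{eq:kernel} in $\R^n$ with a strict minimizer none of whose blowups at the origin is a cone. For this kernel there is no real valued quantity $\Theta(E,R)$, defined for entire minimizers with $0\in\partial E$, that has the following three properties:
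\begin{enumerate}
\item[i.] $\Theta(tE,tR)=\Theta(E,R)$ for all $t>0$.
\item[ii.] $\Theta(E,R)$ is monotone in $R$.
\item[iii.] If $\Theta(E,R)$ is constant in $R$, then $E$ is a cone.
\end{enumerate}
\end{cor}

\begin{proof}
For $n=3$ the first statement is Theorem \ref{thm:main}. For $n>3$, write points as $(h,z)\in\R^3\times\R^{n-3}$, and let $K$ be the kernel of that theorem. Take $0<\alpha<\min a$, and an even function $0\le b\in C_c^\infty(\R^{n-3})$ with integral $1$. Set
\[
K_n(h,z)=\big(K(h)-\alpha|h|^{-3-s}\big)\,|h|^{3-n}\,b(z/|h|)+\alpha'\,|(h,z)|^{-n-s},
\]
where the first summand is zero for $h=0$. This kernel has the form \eqref{eq:kernel}, and $\int K_n\dd z=K$ for a suitable $\alpha'>0$. The sets $\Phi(E_x)\times\R^{n-3}$ then have the same values of \eqref{eq:S} as before. By Lemma \ref{lem:cal}, $E=E_\varphi\times\R^{n-3}$ is a strict minimizer. Its blowups at the origin are its dilates.

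By (i), $\Theta(E,R)$ would be a periodic function of $\log R$. By (ii) it would be constant, and this contradicts (iii).
\end{proof}

\begin{remark}
The restriction $n\ge3$ is necessary. In the plane, a blowup of a minimizer at a boundary point is an entire minimizer, and hence a half plane by \cite{CSV}.
\end{remark}

\section{Other kernels}
Corollary \ref{cor:mono} makes no assumption on how $\Theta$ is built. Whatever extension problem is attached to our kernel, it cannot yield a formula with the properties of \eqref{eq:mono}.

The proof has two limitations. It needs $s$ to be small, since both the calibration and the delay are arranged at $s=0$. We do not know whether Theorem \ref{thm:main} holds for every $s\in(0,1)$. The proof also needs a large ratio $\max a/\min a$. It would be interesting to know whether blowups are cones when $a$ is close to a constant, or when $K(h)=\|h\|^{-n-s}$ for a norm as in \cite{L}.

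\begin{thebibliography}{99}
\bibitem{ASS} F. J. Almgren, R. Schoen and L. Simon. Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals. \emph{Acta Math.} 139 (1977).
\bibitem{C} X. Cabr\'e. Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory. arXiv:1905.10790.
\bibitem{CFSW} X. Cabr\'e, M. M. Fall, J. Sol\`a-Morales and T. Weth. Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay. \emph{J. Reine Angew. Math.} 745 (2018).
\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin. Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{CS} L. Caffarelli and L. Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci. Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. \emph{J. Differential Geom.} 112 (2019).
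\bibitem{CR} M. G. Crandall and P. H. Rabinowitz. Bifurcation from simple eigenvalues. \emph{J. Funct. Anal.} 8 (1971).
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei. Nonlocal $s$-minimal surfaces and Lawson cones. \emph{J. Differential Geom.} 109 (2018).
\bibitem{DP} G. De Philippis and E. Paolini. A short proof of the minimality of Simons cone. \emph{Rend. Semin. Mat. Univ. Padova} 121 (2009).
\bibitem{PW} M. del Pino and J. Wei. Minimality of the Simons cone and entire minimal graphs for the fractional perimeter. arXiv:2612.00928.
\bibitem{L} M. Ludwig. Anisotropic fractional perimeters. \emph{J. Differential Geom.} 96 (2014).
\bibitem{MY} C. Mooney and Y. Yang. The anisotropic Bernstein problem. \emph{Invent. Math.} 235 (2024).
\bibitem{M} F. Morgan. The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing. \emph{Math. Ann.} 289 (1991).
\bibitem{Pa} V. Pagliari. Halfspaces minimise nonlocal perimeter: a proof via calibrations. arXiv:1905.00623.
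\bibitem{P} G. Palatucci. A singular Lawson cone minimizing the fractional perimeter in dimension seven. arXiv:2611.33496.
\bibitem{SV} O. Savin and E. Valdinoci. Regularity of nonlocal minimal cones in dimension 2. \emph{Calc. Var. Partial Differential Equations} 48 (2013).
\bibitem{T} J. Thompson. Stable, $s$-minimal cones in $\R^3$ are flat. arXiv:2612.44703.
\end{thebibliography}

\end{document}
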